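\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{{\mathbf R}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\hl}{{\mathfrak h}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\pf}{\noindent{\it Proof:}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\title{Lagrangian chaos in a randomly stirred container\\ with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
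\maketitle

\begin{abstract}
We consider the 2d Navier--Stokes equations in a bounded domain with the no-slip condition and a white-in-time force, which may consist of two Brownian motions acting in a small disc. For every viscosity we show that the particle flow has a positive Lyapunov exponent and mixes passive scalars, and that the walls prevent the mixing from being exponential.
\end{abstract}

\section{Introduction}

This paper is about what happens to a dye when the fluid in a container is stirred at random. Let $D\subset\R^2$ be a bounded connected domain with smooth boundary, and let the velocity solve
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\sum_i f_i\,\dot\beta_i\,,\qquad \operatorname{div}u=0\,,\qquad u|_{\partial D}=0\,,
\end{equation}
where the $f_i$ are fixed smooth fields and the $\beta_i$ are independent Brownian motions. The particles move by the flow $\dot\Phi_t=u(t,\Phi_t)$, $\Phi_0={\rm id}$, and a passive scalar evolves as $\theta_t=\theta_0\circ\Phi_t^{-1}$. There are two basic questions. The first is whether the Lyapunov exponent
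\begin{equation}\label{lyap}
\lambda=\lim_{t\to\infty}\frac1t\log|D\Phi_t(x)|
\end{equation}
is positive, which is called Lagrangian chaos. The second is whether $\theta_t$ converges weakly to its mean.

On the torus both have been answered. Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos and exponential mixing for forces exciting all high Fourier modes~\cite{BBP1,BBP2}. Cooperman and Rowan extended this to finitely many modes~\cite{CR}; see also~\cite{CZ,NZZ}. All this work is in the periodic setting. To our knowledge, neither question has been settled for~\eqref{NS} in any domain with no-slip walls, even for a force acting on every mode. For localized forces there are results on the velocity field alone, such as~\cite{Sh} for bounded noise and~\cite{LXZ} for slip boundary conditions.

The walls cause three difficulties. The explicit shear and cellular flows which steer particles on the torus are no longer available. The known moment bounds for strong norms of $u$ are very weak~\cite{KV}, and do not give the gradient estimates for the Markov semigroup used on the torus. Finally, particles near a wall hardly move, and the physics literature predicts that this slows the mixing down to a power law~\cite{Gou,LT}.

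We answer both questions, for every $D$ and every $\nu>0$, under an algebraic condition on the $f_i$ which does not involve $\nu$ (Definition~\ref{def}). It holds whenever the $f_i$ span a dense subspace. It also holds for two explicit fields supported in any given disc, and for any family containing them (Proposition~\ref{two}). Under this condition the exponent~\eqref{lyap} is a positive constant, for every initial velocity in $H^1_0$ and almost every $x$ (Theorem~\ref{chaos}). Any finite number of particles become independent and uniformly distributed (Theorem~\ref{equi}), so every scalar is mixed in mean square (Corollary~\ref{mix}). In contrast with the torus, the mixing cannot be exponential (Proposition~\ref{wall}). We do not prove an upper bound for the mixing rate.

Our starting point is an idea of Hu and \v Sver\'ak~\cite{HS}. For randomly forced geodesic flows on a finite-dimensional Lie group, they showed that H\"ormander's condition on the whole phase space, positions included, reduces to a property of the quadratic term: the forced directions must generate everything under its polarization. On a compact group the positions then equidistribute. We carry this out for the group of area-preserving diffeomorphisms of $D$, seen through its action on $k$ particles. The space generated by a localized force is not dense, and unique continuation makes up for this.

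Several other known ideas enter. Brackets are extracted from non-adapted processes by quadratic variation, as in Mattingly--Pardoux~\cite{MP}. Controllability of the linearized system is turned into a stabilizing shift of the noise, as in Hairer--Mattingly~\cite{HM} and Kuksin--Nersesyan--Shirikyan~\cite{KNS}. A zero exponent produces invariant measures on the projective line by the entropy argument of Furstenberg and Ledrappier~\cite{Fur,Led}. The plan of proving them continuous and excluding them by control is that of~\cite{BBP1,CR}, and we use holonomies in the spirit of~\cite{AV}. The additional points here are that the shift needs only logarithmic moments, and that the control step needs no explicit solutions: we let the fluid come to rest and look at pairs of particles.

\section{Preliminaries}

\subsection{Basic notation and setup}

After rescaling, $D$ has area one. We write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Def\vf=\frac12(\nabla\vf+\nabla\vf^T)$. Let $\VV$ be the space of smooth compactly supported divergence-free fields in $D$, let $H$ be its closure in $L^2$, $P$ the orthogonal projection onto $H$, and $A=-P\Delta$ the no-slip Stokes operator. For $s\ge0$ let $V_s$ be the domain of $A^{s/2}$, with norm $|\cdot|_s$ and dual $V_{-s}$. We put $V=V_1$ and $|\cdot|=|\cdot|_0$.

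We use the following standard facts~\cite{FM,Tem}. For $s\ge0$ the projection $P$ is bounded on $H^s(D)$ and $V_s\subset H^s(D)$; in particular $V_{9/4}\subset C^{1,1/4}(\bar D)$. For $0\le s<\frac12$ we have $V_s=H\cap H^s(D)$. For $s>\frac12$ the fields in $V_s$ vanish on $\partial D$.

Let $B(u,v)=P(u\cdot\nabla v)$ and $Q(u,v)=B(u,v)+B(v,u)$. By the Sobolev product rules,
\begin{equation}\label{bil}
|B(u,v)|_{-1/2}\le C|u|_1|v|_1\,,\qquad |B(u,v)|_{3/8}\le C|u|_{11/8}|v|_{11/8}\,.
\end{equation}
For $u\in V_{9/4}$ the operator $Q(u,\cdot)$ maps $V_1\to V_0$ and $V_0\to V_{-1}$. By interpolation,
\begin{equation}\label{Qmap}
Q(u,\cdot)\text{ and its adjoint map }V_s\to V_{s-1}\,,\qquad 0\le s\le1\,.
\end{equation}
For $\vf\in H$ and $g\in\VV$, with $u$ smooth near the support of $g$, integration by parts gives
\begin{equation}\label{strain}
\langle\vf,Q(u,g)\rangle=-2\int_D\Def\vf:(u\otimes g)\,dx\,,
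\end{equation}
where $\Def\vf$ is taken in the sense of distributions.

The family $f_i\in V\cap C^\infty(\bar D)$ is finite or infinite, with $\sum_i\|f_i\|^2_{H^s}<\infty$ for all $s$. Let $W=\sum_if_i\beta_i$. The increments $w_n(t)=W(n+t)-W(n)$, $0\le t\le1$, are independent, with a common Gaussian law $\PP$. Let $\HH$ be its Cameron--Martin space and $E$ the closure of $\HH$ in $C([0,1];V_{19/8})$. Then $\PP$ has full support in $E$. Constants $C$ may depend on $D$, $\nu$, the $f_i$ and the number of particles.

\subsection{The velocity field}

For $u_0\in V$ and $w\in E$ we read~\eqref{NS} on $[0,1]$ as the deterministic equation
\begin{equation}\label{path}
\dot v+\nu Au+B(u,u)=0\,,\qquad u=v+w\,,\qquad u(0)=u_0\,.
\end{equation}
Let $Y$ be the space of $u\in C([0,1];V)\cap C((0,1];V_{9/4})$ for which the norm below is finite, and put
\[
\|u\|_Y=\sup_t\big(|u(t)|_1+t^{5/8}|u(t)|_{9/4}\big)\,,\qquad N=2+\|w\|_E+\sup_t|u|^2+\int_0^1|u|_1^2\,dt\,.
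\]
Note that $Y\subset L^1(0,1;C^{1,1/4}(\bar D))$.

\begin{lemma}\label{euler}
The map $(u_0,w)\mapsto u$ is $C^1$ from $V\times E$ to $Y$. With $K=(2+|u_0|_1)^C\exp(N^C)$ we have
\[
\|u\|_Y\le K\,,\qquad |u(1)|_{9/4}\le\exp(N^C)\,.
\]
If $\delta=|u_0'-u_0|_1+\|w'-w\|_E\le1/K$, then $\|u'-u\|_Y\le K\delta$.
\end{lemma}

\pf We test~\eqref{path} with $Av$ and use $|B(u,u)|\le C|u|^{1/2}|u|_2^{1/2}|u|_1$. This gives
\[
\tfrac d{dt}|v|_1^2\le CN|u|_1^2\,(|v|_1^2+N^2)+CN^2\,,
\]
and Gronwall's inequality bounds $\sup|u|_1$. Duhamel's formula with the first inequality in~\eqref{bil} then bounds $t^{3/16}|u|_{11/8}$, and with the second it bounds $t^{5/8}|u|_{9/4}$. Both bounds are polynomial in $\sup|u|_1$ and $\|w\|_E$. To estimate $u(1)$ we start instead at a time $t_0\le\frac12$ where $|u(t_0)|_1^2\le2N$.

For $r=u'-u$ the nonlinear terms are $B(u',r)+B(r,u)$. The energy estimate for $v'-v$ has the Gronwall factor $\exp(CN)$, so that $N'\le CN^2$ when $\delta\le1/K$. In the $H^1$ estimate we use
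\[
|B(u',r)|\le C\|u'\|_{L^4}|r|_1^{1/2}|r|_2^{1/2}\,,\qquad |B(r,u)|\le C|r|^{1/2}|r|_2^{1/2}|u|_1\,.
\]
Only $\int\|u'\|_{L^4}^4\le N^C$ enters the exponent; the second term contributes a source $C|r|^2|u|_1^4$, which is already controlled. The bound in $Y$ follows by Duhamel's formula as before. Finally, by~\eqref{bil} the Duhamel term is a bounded bilinear map on $Y$, and the linearized equation is uniquely solvable. The implicit function theorem gives the $C^1$ dependence.\done

Let $N_n$ be the quantity $N$ on $[n,n+1]$. It\^o's formula for the energy gives $\sup_n\EE N_n^p<\infty$ for every $u_0$ and $p$; see~\cite{KS}. By Lemma~\ref{euler} the laws of $u(t)$, $t\ge1$, are tight in $V$. We fix a limit point $\mu$ of their time averages for $u_0=0$. It is stationary, and $\log K$ is integrable for $\mu\otimes\PP$. By construction, every point of the support of $\mu$ can be approached by solutions starting from rest. The support also contains $0$, because it is closed and invariant under the unforced dynamics.

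\subsection{The particles}

The maps $\Phi_t$ are area-preserving $C^1$ diffeomorphisms of $\bar D$. Let $D^{(k)}$ be the set of $k$-tuples of distinct points of $D$; it is connected. Our phase space is the open set $Z=V\times D^{(k)}$ in $X=V\times\R^{2k}$. For $z=(u_0,x_1,\dots,x_k)$ we write $x_j(t)=\Phi_t(x_j)$ and
\[
z(t)=(u(t),x_1(t),\dots,x_k(t))\,,\qquad F(z,w)=z(1)\,,\qquad a(z,w)=D\Phi_1(x_1)\in SL_2(\R)\,.
\]
The map $F$ is $C^1$, the map $a$ is continuous, and $D_zF$ is compact because $V_{9/4}\subset V$ is compact. The Markov chain $z_{n+1}=F(z_n,w_n)$ has the stationary measure
\[
\rho=\mu\otimes dx_1\cdots dx_k\,.
\]
We put $a_n=a(z_n,w_n)$ and $J_n=a_{n-1}\cdots a_0=D\Phi_n(x_1)$.

We do not know that $\int_0^1\|\nabla u\|_\infty dt$ has a finite expectation. We therefore work near a single trajectory, with the quantity $M=\sum_j\int_0^1|\nabla u(t,x_j(t))|\,dt$.

\begin{lemma}\label{lagr}
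Let $\Lambda=(Ke^M)^C$. Then $\log\Lambda$ is integrable for $\rho\otimes\PP$. If $\delta=|z'-z|+\|w'-w\|_E\le1/\Lambda$, then
\[
\sup_{t\le1}|z'(t)-z(t)|\le\Lambda\delta\,,\qquad |a(z',w')^{-1}a(z,w)-I|\le\Lambda\delta^{1/4}\,.
\]
\end{lemma}

\pf Since the flow preserves area, the average of $M$ over the positions is at most $C\int_0^1|u|_1dt$. This gives the integrability. The distance $d=|x_j'-x_j|$ satisfies
\[
\dot d\le\|u'-u\|_\infty+\big(|\nabla u(t,x_j)|+C\|u\|_{C^{1,1/4}}\,d^{1/4}\big)\,d\,.
\]
As long as $d\le K^{-4}$ this gives $d\le CKe^M\delta$, and a continuity argument gives the first estimate. Hence $\int_0^1|\nabla u'(t,x_1')-\nabla u(t,x_1)|\,dt\le CK(Ke^M\delta)^{1/4}\le1$. The second estimate follows from the linear equations for the two Jacobians.\done

\subsection{Interior regularity and unique continuation}\label{ucs}

By~\eqref{strain}, the adjoint of the linearized equation is
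\begin{equation}\label{adj}
-\partial_t\vf-\nu\Delta\vf-2(\Def\vf)u+\nabla\pi=0\,,\qquad\operatorname{div}\vf=0\,.
\end{equation}
Suppose that $w$ is continuous with values in every $H^s$. Then $u$ is continuous in $t>0$ with values in $C^\infty(D)$. The same holds locally for any $\vf\in C_tL^2$ which solves~\eqref{adj} in an open set. Indeed, if the field ($v$ or $\vf$) is locally in $L^\infty_tH^s$, its curl solves a heat equation with right-hand side locally in $L^\infty_tH^{s-2}$. The field is then locally in $C_tH^{s+1/2}$, and we iterate.

We need the following case of a theorem of Fabre~\cite{Fab}, which extends that of Fabre and Lebeau~\cite{FL}.

\medskip\noindent
{\sl Let $O\subset\R^2$ be open and connected, $I$ an interval, and $b,c$ a continuous vector and matrix field on $I\times O$. Let $\psi\in L^2(I;H^1_{\rm loc}(O))$ and $\pi\in L^2_{\rm loc}(I\times O)$ solve
\[
\partial_t\psi-\Delta\psi+b\cdot\nabla\psi+c\,\psi+\nabla\pi=0\,,\qquad\operatorname{div}\psi=0\,.
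\]
If $\psi=0$ on $I\times O'$ for some non-empty open $O'\subset O$, then $\psi=0$.}

\medskip\noindent
It applies to~\eqref{adj} after reversing and rescaling time, since $2(\Def\vf)u=u\cdot\nabla\vf-(\nabla u)^T\vf+\nabla(u\cdot\vf)$.

\section{Random forcing and the motion of particles}

\subsection{The hull of the forcing}

The double Lie bracket of two constant vector fields $f,g$ on $H$ with the Navier--Stokes drift is, up to sign, the constant field $Q(f,g)$. This is the computation behind~\cite{HS}. Because of the walls we will use it only for compactly supported $g$.

\begin{definition}\label{def}
The hull $\hl$ of the forcing is the smallest closed subspace of $H$ which contains all $f_i$, and contains all $Q(f_i,g)$ whenever $g\in\hl\cap\VV$. The forcing is non-degenerate if there is an open segment $\Gamma\subset D$ with the following property: if $\vf\in H$ is orthogonal to $\hl$ and smooth near a point of $\Gamma$, then $\Def\vf$ vanishes to infinite order at that point.
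\end{definition}

The forcing is clearly non-degenerate if the $f_i$ span a dense subspace of $H$. Non-degeneracy persists when further fields are added, or when the $f_i$ are multiplied by non-zero constants.

\begin{proposition}\label{two}
Every disc in $D$ contains the supports of two fields $f_1,f_2\in\VV$ which form a non-degenerate forcing.
\end{proposition}

\pf We place small dipoles in the rigidly rotating cores of small vortices; such cores are used for another purpose in~\cite{CF}. Choose coordinates so that the disc contains $[-2\ell,2\ell]^2$, and put
\[
\Gamma=(-\ell,\ell)\times\{0\}\,,\qquad\Sigma=[-\ell,\ell]\times\{0,\ell,\ell/2,\ell/3,\dots\}\,.
\]
As $\Sigma$ is compact and nowhere dense, there are distinct points $c_j\notin\Sigma$ inside the square whose set of accumulation points is $\Sigma$. Each $c_j$ is isolated. We can therefore choose $r_j\le\frac12$, $r_j\to0$, so that the discs with centers $c_j$ and radii $2r_j$ are disjoint and lie in the square.

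Let $\chi$ and $\zeta\ne0$ be smooth radial functions, with $\chi=1$ for $|y|\le1$, $\chi$ supported in $|y|<2$, and $\zeta$ supported in $|y|<1$. Put $g=\nabla^\perp\partial_1\zeta$ and $g'=\nabla^\perp\partial_2\zeta$. With $y=(x-c_j)/r_j$, let
\[
\eta_j(x)=\chi(y)(x-c_j)^\perp\,,\qquad g_j(x)=g(y)\,,\qquad g_j'(x)=g'(y)\,.
\]
Take a strictly decreasing sequence $0<\alpha_j\le r_j^{\,j}$ and set
\[
f_1=\sum_j\alpha_j\eta_j\,,\qquad f_2=\sum_j\alpha_jg_j\,.
\]
Both series converge with all derivatives. The identity
\[
x^\perp\cdot\nabla(\nabla^\perp\psi)+(\nabla^\perp\psi)\cdot\nabla x^\perp=\nabla^\perp(x^\perp\cdot\nabla\psi)-2\nabla\psi
\]
gives $Q(f_1,g_j)=-\alpha_jg_j'$ and $Q(f_1,g_j')=\alpha_jg_j$. Applying $Q(f_1,\cdot)$ repeatedly to $f_2$, we find that $\sum_j\alpha_j^{2n+1}g_j\in\hl$ for all $n\ge0$. Dividing by $\alpha_1^{2n+1}$ and letting $n\to\infty$ shows that $g_1\in\hl$. We subtract the first term and repeat. Thus all $g_j$, and hence all $g_j'$, lie in $\hl$. Applying $Q(f_2,\cdot)$ we see that $Q(g_j,g_j)$ and $Q(g_j,g_j')$ lie in $\hl$ as well.

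Let $\vf\perp\hl$ be smooth near $c\in\Sigma$. We apply~\eqref{strain} to these two fields, divide by $r_j^2$, and let $c_j\to c$ along a subsequence. It follows that $\Def\vf(c)$ is orthogonal to the matrices
\[
\int g\otimes g=b\begin{pmatrix}1&0\\0&3\end{pmatrix},\qquad\int g\otimes g'=-b\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad b=\int(\partial_1\partial_2\zeta)^2>0\,.
\]
Being symmetric and trace-free, it is zero. So near a point of $\Gamma$ where $\vf$ is smooth, $\Def\vf$ vanishes on infinitely many lines accumulating at $\Gamma$. By Rolle's theorem it vanishes to infinite order on $\Gamma$.\done

From now on the forcing is assumed to be non-degenerate.

\subsection{The linearized system}

Let $E_0$ be the set of $w\in E$ which are continuous with values in every $H^s$ and have the following property. For every dyadic interval $I$ and every continuous $b\colon I\to V_{-19/8}$, along the dyadic partitions of $I$,
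\begin{equation}\label{qv}
\sum_l\langle b(t_l),w(t_{l+1})-w(t_l)\rangle^2\to\int_I\sum_i\langle b(t),f_i\rangle^2\,dt\,.
\end{equation}
This set has full measure. Indeed, for a countable dense set of constant $b$ this is L\'evy's theorem. The general case follows by approximation, since $\sum_l|w(t_{l+1})-w(t_l)|_{19/8}^2$ is almost surely bounded.

\begin{theorem}\label{dense}
For all $k\ge1$, $z\in Z$ and $w\in E_0$, the operator $D_wF(z,w)\colon\HH\to X$ has dense range.
\end{theorem}

\pf We work on the time interval $[\frac12,1]$, where $u$ is continuous in $V_{9/4}$. A variation $h\in\HH$ with $\dot h$ supported there produces variations $\xi,y_j$ of $u,x_j$ given by
\[
\dot\xi+\nu A\xi+Q(u,\xi)=\dot h\,,\qquad\dot y_j=\nabla u(t,x_j)y_j+\xi(t,x_j)\,.
\]
Let $U(t,s)$ be the propagator of the first equation. By~\eqref{Qmap}, $|U(t,s)g|_r\le C(t-s)^{-r/2}|g|$ for $0\le r\le\frac98$.

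Suppose that $\langle\vf_*,\xi(1)\rangle+\sum_jp_j(1)\cdot y_j(1)=0$ for all such $h$, where $\vf_*\in V_{-1}$ and $p_j(1)\in\R^2$. We must show that $\vf_*$ and the $p_j(1)$ vanish.

\smallskip\noindent
{\it The adjoint solution.} Let $-\dot p_j=\nabla u(t,x_j)^Tp_j$ and $S(t)=\sum_jp_j(t)\delta_{x_j(t)}$. For $s<1$ define $\vf(s)\in H$ by
\begin{equation}\label{phi}
\langle\vf(s),g\rangle=\langle\vf_*,U(1,s)g\rangle+\int_s^1\langle S(t),U(t,s)g\rangle\,dt\,.
\end{equation}
By Duhamel's formula our assumption reads $\int\langle\vf,\dot h\rangle\,dt=0$, so $\langle\vf,f_i\rangle\equiv0$ for all $i$. Moreover,
\begin{equation}\label{weak}
\tfrac d{dt}\langle\vf,g\rangle=\langle\vf,\nu Ag+Q(u,g)\rangle-\langle S,g\rangle\,,\qquad g\in V_2\,.
\end{equation}
All bounds below are local in $t\in(\frac12,1)$. The source $S$ is bounded in $V_{-17/16}$ and Lipschitz in $V_{-17/8}$. The first fact, \eqref{Qmap} and Duhamel's formula give $\vf\in C_tV_{7/8}$. Then $\vf-(\nu A)^{-1}S$ solves a backward Stokes equation with right-hand side bounded in $V_{-1/8}$. By maximal regularity,
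\begin{equation}\label{reg}
\vf\in C_tV_{7/8}\cap H^1_tV_{-1/8}\,.
\end{equation}

\smallskip\noindent
{\it The brackets.} Suppose that $g\in\VV$ and $\langle\vf,g\rangle\equiv0$. With $u=v+w$, equation~\eqref{weak} becomes $e(t)+\langle b(t),w(t)\rangle=0$, where
\[
e=\langle\vf,\nu Ag+Q(v,g)\rangle-\langle S,g\rangle\,,\qquad\langle b,f\rangle=\langle\vf,Q(f,g)\rangle\,.
\]
By~\eqref{path}, $v$ is Lipschitz in $V_{1/4}$ and bounded in $V_{9/4}$. The form $(\vf,v)\mapsto\langle\vf,Q(v,g)\rangle$ is bounded on $V_{-1/8}\times V_{9/4}$ and on $V_{7/8}\times V_{1/4}$. So by~\eqref{reg}, $e$ and $b$ are absolutely continuous. In terms of increments over $[t_l,t_{l+1}]$,
\[
\langle b(t_l),\Delta w\rangle=-\Delta e-\langle\Delta b,w(t_{l+1})\rangle\,.
\]
The sum of the squares of the right-hand sides tends to zero. By~\eqref{qv}, $\langle\vf,Q(f_i,g)\rangle\equiv0$ for all $i$. Hence the closed subspace $\{g\in H:\langle\vf,g\rangle\equiv0\}$ contains $\hl$.

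\smallskip\noindent
{\it Unique continuation.} Fix $t_0\in(\frac12,1)$. Choose a small disc $O$ centered on $\Gamma$ and cut in two by it, and an interval $I$ around $t_0$, so that the particles stay away from $\bar O$ for $t\in I$. Away from the particles $\vf$ solves~\eqref{adj} and is smooth in $x$. By~\eqref{reg} its pressure is locally in $L^2$. The field $\partial_t\vf$ is divergence-free with smooth curl, so it belongs to $L^2(I;C^\infty(O))$.

By non-degeneracy, $\Def\vf$ vanishes to infinite order on $\Gamma\cap O$. So do the second derivatives of $\vf$, which are linear combinations of first derivatives of $\Def\vf$. Thus there is a rigid field $\kappa=c(t)+\Omega(t)x^\perp$, with $c\in H^1(I)$, such that $\psi=\vf-\kappa$ vanishes to infinite order on $\Gamma\cap O$. The curl of~\eqref{adj} on $\Gamma$ shows that $\Omega$ is constant. Since $\Def\kappa=0$, the field $\kappa$ solves~\eqref{adj} with pressure $\dot c\cdot x$. Therefore $\psi$ solves~\eqref{adj} away from the particles.

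Let $\psi^+$ be equal to $\psi$ on one half of $O$ and to zero on the other. It is smooth in $x$, divergence-free, and satisfies the curl of~\eqref{adj} in $O$. So it solves~\eqref{adj} there with a locally square integrable pressure, and $\psi^+=0$ by Fabre's theorem. We apply that theorem again, to $\psi$, in $D$ with small closed discs around the $x_j(t_0)$ removed, on an interval so short that the particles stay in these discs. Letting the discs shrink, we obtain $\vf(t_0)=\kappa(t_0)$ almost everywhere in $D$. But $\vf(t_0)\in V_{7/8}$ vanishes on $\partial D$, and so $\kappa(t_0)=0$.

\smallskip
We have shown that $\vf\equiv0$. By~\eqref{weak}, $\sum_jp_j\cdot g(x_j)=0$ for all $g\in\VV$. As the particles are distinct, all $p_j$ vanish. Letting $s\to1$ in~\eqref{phi} with $g\in V$ gives $\vf_*=0$.\done

\subsection{Motions from rest to rest}

Without forcing, the energy decays exponentially. By Lemma~\ref{euler} and interpolation $u$ tends to zero in $V$, and near zero the derivative of the time-one map is close to $e^{-\nu A}$. Hence $u$ and its derivative with respect to $u_0$ decay exponentially in the norm $Y$ of successive unit intervals, locally uniformly in $u_0$. The particle flow and its Jacobian therefore converge as $t\to\infty$. The limit is an area-preserving $C^1$ diffeomorphism $\Psi(u_0)$ of $\bar D$, and $\Psi(u_0)x$ is a $C^1$ function of $(u_0,x)$.

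Now start from rest, force by $w\in E$ on $[0,1]$, and let the fluid come to rest again. The particles are moved by the diffeomorphism
\[
T_w=\Psi(u(1))\circ\Phi_1\,.
\]
The map $(w,x)\mapsto T_wx$ is $C^1$, and $T_w\to{\rm id}$ in $C^1$ as $w\to0$. Let $\mathcal S$ be the semigroup generated by the $T_w$, acting on $D^{(k)}$.

\begin{lemma}\label{control}
{\rm(i)} For $w\in E_0$ and $x\in D^{(k)}$, the derivative of $w\mapsto T_wx$ maps $\HH$ onto $\R^{2k}$. In particular, the image of any non-empty open subset of $E$ has interior points.

{\rm(ii)} Every orbit of $\mathcal S$ is dense in $D^{(k)}$.

{\rm(iii)} Let $z\in Z$ and let $\mathcal B$ be an open set meeting the support of $\rho$. Then the chain started from $z$ lies in $\mathcal B$ with positive probability at every sufficiently large time $n$.
\end{lemma}

\pf The map in (i) is $F((0,x),\cdot)$ followed by $(u,y)\mapsto\Psi(u)y$, whose derivative is onto. So (i) follows from Theorem~\ref{dense} and the density of $E_0$.

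For (ii) we use conservation of volume, as in~\cite{Lob}. The interior $O$ of an orbit is non-empty, and $TO\subset O$ for $T\in\mathcal S$. These two sets have the same volume, so $T\bar O=\bar O$, with closures taken in $D^{(k)}$. The boundary of $\bar O$ is therefore invariant and nowhere dense. By (i) it is empty, and by connectedness $\bar O=D^{(k)}$.

For (iii), recall that the support of $\mu$ can be approached from rest. So there is a non-empty open $O\subset D^{(k)}$ and a finite sequence of paths in $E$ which carries a neighborhood of $\{0\}\times O$ into $\mathcal B$. Without forcing, $z$ tends to a state $(0,y)$. By (ii), some $T_{w^m}\cdots T_{w^1}y$ lies in $O$. We wait, apply $w^1$, wait, and so on. If the waiting times are long we end in the above neighborhood, and the last of them can be prolonged at will. Since $F$ is continuous and $\PP$ has full support, (iii) follows.\done

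We call $z$ {\it recurrent} if the chain started from $z$ almost surely enters every open set meeting the support of $\rho$.

\begin{lemma}\label{rec}
Let $u_0\in V$. For almost every $x\in D^{(k)}$ the state $(u_0,x)$ is recurrent. Moreover, its chain and an independent chain with initial law $\rho$ almost surely visit each such open set at a common time.
\end{lemma}

\pf Take $x$ uniformly distributed. The positions are then uniformly distributed at all times, so the laws of the pair of chains are tight in $Z\times Z$. Hence almost surely the pair returns infinitely often to some compact set. The probability of ever hitting $\mathcal B\times\mathcal B$ is a lower semicontinuous function of the initial pair. It is positive by Lemma~\ref{control}(iii), and so it is bounded below on compact sets. By L\'evy's zero-one law, $\mathcal B\times\mathcal B$ is hit almost surely. It remains to use a countable base and Fubini's theorem.\done

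\subsection{Equidistribution of particles}

We next show that all trajectories starting near a typical point can be made to follow it, at the price of a small change in the law of the noise.

\begin{lemma}\label{shadow}
Let $\gamma>0$. There is a point $\tilde z$ in the support of $\rho$ with the following property; if $\rho$ is ergodic, almost every point has it. Let $\tilde z(t)$ be the trajectory from $\tilde z$ driven by $(w_n)$. For each $\ve>0$ there are an open ball $\mathcal B$ centered at $\tilde z$, an event $\Omega_\ve$ of probability at least $1-\ve$, and for each $z\in\mathcal B$ a random sequence $(w_n^z)$, such that:

{\rm(a)} the law of $(w_n^z)$ is within $\ve$ of the law of $(w_n)$ in total variation;

{\rm(b)} on $\Omega_\ve$ each $w_n^z$ is continuous in $z$, and the trajectory from $z$ driven by $(w_n^z)$ satisfies
\[
|z(t)-\tilde z(t)|\le e^{-\gamma n}\quad(n\le t\le n+1)\,,\qquad|a_n^{-1}\tilde a_n-I|\le e^{-\gamma n}\,.
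\]
\end{lemma}

\pf Replacing $\rho$ by a typical ergodic component, we may assume that it is ergodic and that $\log\Lambda$ is integrable. Expectations below refer to $\rho\otimes\PP$. Put $q=4\gamma+4$ and $\delta=e^{-q-1}$. Let $(e_i)$ be an orthonormal basis of $\HH$, and let $w^i$ be the corresponding independent Gaussian coordinates of $w$.

Let $R_1=0,R_2,\dots$ be a sequence which is norm-dense among the finite-rank operators $X\to\HH$, each with range in the span of finitely many $e_i$. Since $D_zF$ is compact and $D_wF$ has dense range, $\inf_j\|D_zF+D_wF\,R_j\|=0$ almost surely. By monotone convergence there is $m$ with
\[
\EE\log\Big(\delta+\min_{j\le m}\|D_zF+D_wF\,R_j\|\Big)<-q\,.
\]
Write a minimizer as $\sum_{j\le m}1_{G_j}(z,w)R_j$. We approximate the indicators in measure by functions with values in $[0,1]$ which, for $z$ in each element of a finite partition of $Z$, are smooth compactly supported functions of finitely many $w^i$. The derivatives of $F$ are bounded by $C\Lambda$. By dominated convergence we obtain a bounded operator-valued function $R(z,w)$ of this form with
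\[
\EE\log\big(\delta+\|D_zF+D_wF\,R\|\big)<-q\,.
\]
For fixed $z$ and small $\xi\in X$, the map $w\mapsto w+R(z,w)\xi$ changes finitely many Gaussian coordinates by a diffeomorphism. This diffeomorphism is $C|\xi|$-close to the identity in $C^1$, and equals the identity outside a fixed compact set. Therefore
\begin{equation}\label{tv}
\text{the law of }w+R(z,w)\xi\text{ is within }C|\xi|\text{ of }\PP\text{ in total variation.}
\end{equation}

For small $r>0$ let
\[
L_r(z,w)=\delta+\sup\Big\{\frac{|F(z+\xi,w+R\xi)-F(z,w)|}{|\xi|}:\ 0<|\xi|<\frac r{\Lambda(z,w)}\,,\ z+\xi\in Z\Big\}\,.
\]
By Lemma~\ref{lagr}, $L_r\le C\Lambda$. As $r\to0$, $L_r$ decreases to $\delta+\|D_zF+D_wF\,R\|$. So we can fix $r$ with $\EE\log L_r<-q$. By Birkhoff's theorem, for almost every $\tilde z$ and every $\ve$ there is $C_0\ge1$ such that the event
\[
\Omega_\ve=\Big\{\prod_{l<n}L_r(\tilde z_l,w_l)\le C_0e^{-qn}\ \text{ and }\ \Lambda(\tilde z_n,w_n)\le C_0e^n\ \text{ for all }n\Big\}
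\]
has probability at least $1-\ve$.

Let $\mathcal B$ have a small radius $r_0<r/C_0^2$. For $z\in\mathcal B$ we define recursively $\xi_n=z_n-\tilde z_n$ and
\[
w_n^z=w_n+R(\tilde z_n,w_n)\,\xi_n\,1_{\{|\xi_n|\le C_0r_0e^{-qn}\}}\,,\qquad z_{n+1}=F(z_n,w_n^z)\,.
\]
Both $\tilde z_n$ and $\xi_n$ are determined by $w_0,\dots,w_{n-1}$. Applying~\eqref{tv} conditionally at each step, we bound the total variation distance in (a) by $CC_0r_0\sum_ne^{-qn}$. On $\Omega_\ve$, induction gives $|\xi_n|\le C_0r_0e^{-qn}<r/\Lambda(\tilde z_n,w_n)$. The indicator is then always one, so $w_n^z$ is continuous in $z$. For small $r_0$ we obtain (a), and (b) follows from Lemma~\ref{lagr}.\done

\begin{theorem}\label{equi}
Let the forcing be non-degenerate, $u_0\in V$ and $k\ge1$. For almost every $(x_1,\dots,x_k)$, the law of $(u(t),\Phi_t(x_1),\dots,\Phi_t(x_k))$ converges weakly to $\mu\otimes dx_1\cdots dx_k$ as $t\to\infty$.
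\end{theorem}

\pf Let $G$ be a Lipschitz function on $Z$ with $|G|\le1$, and let $\mathcal B$ be the ball of Lemma~\ref{shadow}. For $z\in\mathcal B$ that lemma gives
\[
\limsup_{t\to\infty}\big|\EE G(z(t))-\EE G(\tilde z(t))\big|\le4\ve\,.
\]
By Lemma~\ref{rec}, our chain and an independent stationary one are both in $\mathcal B$ at some finite time. The strong Markov property gives $\limsup_t|\EE G(z(t))-\int G\,d\rho|\le8\ve$, and $\ve$ is arbitrary.\done

In particular $\rho$ is ergodic for the chain.

\begin{corollary}\label{mix}
For every $u_0\in V$ and every $\theta_0\in L^2(D)$ with mean $\bar\theta$, we have $\EE\|\theta_t-\bar\theta\|^2_{H^{-1}}\to0$.
\end{corollary}

\pf We may assume that $\bar\theta=0$. For $g\in C(\bar D)$, the theorem with $k=2$ gives
\[
\EE\Big(\int\theta_tg\,dx\Big)^2=\iint\theta_0(x)\theta_0(y)\,\EE\big[g(\Phi_tx)g(\Phi_ty)\big]\,dx\,dy\to0\,.
\]
We apply this to the Dirichlet eigenfunctions of the Laplacian. The high modes contribute uniformly little to the $H^{-1}$ norm, because $\|\theta_t\|_{L^2}$ is conserved.\done

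\subsection{The Lyapunov exponent}

We can now prove the main result.

\begin{theorem}\label{chaos}
Let the forcing be non-degenerate and let $\nu>0$. There is a constant $\lambda>0$ such that for every $u_0\in V$, almost surely,
\[
\lim_{t\to\infty}\frac1t\log|D\Phi_t(x)|=\lambda\qquad\text{for almost every }x\in D\,.
\]
\end{theorem}

\pf Take $k=1$. By Kingman's theorem, $\frac1n\log|J_n|$ converges to a constant $\lambda\ge0$, almost surely and in $L^1$, when the initial law is $\rho$. We apply Lemma~\ref{shadow} with $\gamma=2\lambda+3$, at a point $\tilde z$ from which this convergence holds almost surely.

For $z\in\mathcal B$ let $J_n^z$ be the Jacobian of the trajectory in that lemma, and put $\Theta_n(z)=(J_n^z)^{-1}\tilde J_n$. Then
\[
\Theta_{n+1}=\Theta_n\,\tilde J_n^{-1}(a_n^{-1}\tilde a_n)\tilde J_n\,.
\]
As $|\tilde J_n^{-1}|=|\tilde J_n|=e^{\lambda n+o(n)}$, almost surely on $\Omega_\ve$
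\begin{equation}\label{hol}
\text{the continuous maps }\Theta_n\colon\mathcal B\to SL_2(\R)\text{ are bounded and converge uniformly.}
\end{equation}
Thus from any point of $\mathcal B$ the exponent equals $\lambda$ with probability at least $1-2\ve$. From a recurrent state it therefore equals $\lambda$ almost surely. Between the times $n$ and $n+1$, $\log|D\Phi_t(x)|$ changes by at most the quantity $M$ of that interval. This has a bounded second moment when $x$ is uniform, so it is $o(n)$. By Lemma~\ref{rec} it only remains to show that $\lambda>0$. Suppose that $\lambda=0$.

\smallskip\noindent
{\it Invariant measures on the projective line.} Let $\sigma$ be the uniform measure on the projective line, on whose measures $SL_2(\R)$ acts by push-forward. Put $m_n(z)=\EE_z[J_n^{-1}\sigma]$, so that $m_{n+1}(z)=\EE_z[a_0^{-1}m_n(z_1)]$. Let $\Ent$ denote relative entropy. With initial law $\rho$, set
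\[
h_n=\EE\,\Ent(m_n(z_0)\,|\,\sigma)\,,\qquad b_n=\EE\int\log|J_n^{-1}e|\,d\sigma(e)\,.
\]
The density of $a^{-1}\sigma$ at a unit vector $e$ is $|ae|^{-2}$. It follows that $0\le h_n\le2\EE\log|J_n|$, and by stationarity
\[
\EE\,\Ent\big(a_0^{-1}m_n(z_1)\,|\,\sigma\big)=h_n+2(b_{n+1}-b_n)\,.
\]
Subtracting $h_{n+1}$ turns the left side into the entropy relative to the mean $m_{n+1}(z_0)$. Summing, we get
\[
\sum_{n<l}\EE\,\Ent\big(a_0^{-1}m_n(z_1)\,|\,m_{n+1}(z_0)\big)=2b_l-h_l\le2\EE\log|J_l|=o(l)\,.
\]
Let $\bar m_l=\frac1l\sum_{n<l}m_n$. By Pinsker's inequality, $a_0^{-1}\bar m_l(z_1)-\bar m_l(z_0)\to0$ in total variation, in the mean and hence almost surely along a subsequence. For every $z\in Z$ let $m(z)$ be the weak limit of $\bar m_l(z)$ along a fixed free ultrafilter on this subsequence. Then
\begin{equation}\label{inv}
J_n\,m(z_0)=m(z_n)\quad\text{for all }n\,,\text{ almost surely for the initial law }\rho\,.
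\end{equation}

\smallskip\noindent
{\it Continuity at recurrent states.} Let $z$ be recurrent, let $\tau$ be the time at which its chain enters $\mathcal B$, and choose $n_0$ with $\PP(\tau>n_0)\le\ve$. We drive the chain from a nearby state $z'$ by the same noise up to time $\tau$. For $n\ge n_0$, and up to errors $O(\ve)$ in total variation,
\[
m_n(z')\approx\EE\big[(J_\tau')^{-1}m_{n-\tau}(z_\tau');\ \tau\le n_0\big]\,,\qquad m_l(y)\approx\EE\big[\Theta_l(y)\tilde J_l^{-1}\sigma;\ \Omega_\ve\big]\quad(y\in\mathcal B)\,.
\]
As $z'\to z$ we have $z_\tau'\to z_\tau\in\mathcal B$ and $J_\tau'\to J_\tau$. By~\eqref{hol}, $(J_\tau')^{-1}\Theta_l(z_\tau')$ converges to $J_\tau^{-1}\Theta_l(z_\tau)$ uniformly in $l$. Dominated convergence gives, for each continuous $\psi$ on the projective line,
\[
\limsup_{z'\to z}\ \sup_{n\ge n_0}\Big|\int\psi\,dm_n(z')-\int\psi\,dm_n(z)\Big|\le C\ve\|\psi\|_\infty\,.
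\]
As $\ve$ is arbitrary, $m$ is continuous at $z$.

Let $D_0$ be the set of $x$ for which $(0,x)$ is recurrent. It has full measure by Lemma~\ref{rec}. We write $m_x=m(0,x)$, and claim that for all $w\in E$
\begin{equation}\label{rest}
DT_w(x)\,m_x=m_{T_wx}\qquad\text{whenever }x,\,T_wx\in D_0\,.
\end{equation}
Indeed, for the initial state $(0,x)$ and the noise $(w,0,0,\dots)$, the pair $(z_n,J_n)$ converges to $((0,T_wx),DT_w(x))$. For each $n$ these data lie in the support of $\rho\otimes\PP^n$, so they can be approximated by data satisfying~\eqref{inv}. Continuity of $m$ at the two rest states gives~\eqref{rest}.

\smallskip\noindent
{\it The contradiction.} Fix $x_0\in D_0$. If the stabilizer of $m_{x_0}$ in $SL_2(\R)$ is compact, it preserves an inner product $s_0$. Otherwise, by Furstenberg's lemma~\cite{Fur}, $m_{x_0}$ is carried by one or two lines, and the stabilizer preserves this set $s_0$. In both cases $s(a\,m_{x_0})=a\,s_0$ defines an equivariant map on the orbit of $m_{x_0}$.

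By Lemma~\ref{control}(i) there are a disc $O$ and paths $w(y)$, depending continuously on $y\in O$, with $T_{w(y)}x_0=y$. Put $s_y=DT_{w(y)}(x_0)\,s_0$. This is continuous on $O$, and by~\eqref{rest} it equals $s(m_y)$ for $y\in O\cap D_0$. Using~\eqref{rest} again we obtain
\begin{equation}\label{struct}
DT_w(y)\,s_y=s_{T_wy}\qquad\text{for }y\in O\cap T_w^{-1}O\,,
\end{equation}
first for almost every $y$ and then for all $y$ by continuity. We will find $y\ne y'$ such that $(T_wy,T_wy')$ stays in a set with empty interior for all small $w$. This contradicts Lemma~\ref{control}(i) with $k=2$.

If $s_0$ is an inner product, then $s$ is a continuous Riemannian metric on $O$. Let $d$ be its distance function. For nearby points $y\ne y'$ and small $w$, \eqref{struct} gives $d(T_wy,T_wy')=d(y,y')$. The level sets of $d$ have empty interior.

Otherwise $s$ consists of one or two continuous line fields. Let $e$ be one of them. For small $w$ the map $T_w$ is close to the identity in $C^1$, so it preserves $e$ near the center $y_0$ of $O$. By Peano's theorem there is an integral curve $c(t)$ of $e$ with $c(0)=y_0$. Take a small $w\in E_0$ and, by Lemma~\ref{control}(i), a direction $h\in\HH$ which moves $T_wy_0$ transversally to $e$. Then
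\[
(r,t)\mapsto T_{w+rh}\,c(t)
\]
is a local $C^1$ diffeomorphism at $(0,0)$, and its $t$-lines are tangent to $e$. So near $T_wy_0$ the coordinate $r$ is a $C^1$ function with non-zero differential, constant on every integral curve of $e$. Let $y\ne y'$ be the ends of a short integral arc in that neighborhood. For all sufficiently small $w'$, the map $T_{w'}$ takes this arc to another one in the same neighborhood. Hence $r(T_{w'}y)=r(T_{w'}y')$, and the pair stays in a hypersurface.\done

\noindent
{\it Remarks.} 1. Some condition on the forcing is necessary. If $D$ is a disc, the $f_i$ are circular fields and $u_0=0$, then all particles stay on their circles, and there is no mixing.

\noindent
2. Non-degeneracy was used only through Theorem~\ref{dense}. The results therefore hold for any forcing for which the conclusion of that theorem is true.

\subsection{A calculation near the wall}

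On the torus a positive exponent goes together with exponential mixing~\cite{BBP2,CR}. Here it does not, whatever the forcing.

\begin{proposition}\label{wall}
Let $u_0\in V$, and let $\theta_0\in C(\bar D)$ be larger than its mean $\bar\theta$ at every point of $\partial D$. Then for every $\ve>0$, almost surely,
\[
\|\theta_t-\bar\theta\|_{H^{-1}}\ge\exp(-t^\ve)\qquad\text{for all large }t\,.
\]
\end{proposition}

\pf Let $d$ be the distance to $\partial D$. Choose $d_0,c>0$ so that $d$ is smooth and $\theta_0-\bar\theta\ge c$ in the layer $\{d\le d_0\}$. Since $u$ is divergence-free and vanishes on $\partial D$, the function $u\cdot\nabla d$ vanishes there together with its gradient. Along a particle path in the layer we therefore have
\[
|\dot d|\le C\|u\|_{C^{1,1/4}}\,d^{5/4}\,,\qquad\text{that is,}\qquad\Big|\frac{d}{dt}\,d^{-1/4}\Big|\le C\|u\|_{C^{1,1/4}}\,.
\]
Put $\delta_t=\big(d_0^{-1/4}+C\int_0^t\|u\|_{C^{1,1/4}}ds\big)^{-4}$. A particle which is within $\delta_t$ of the wall at time $t$ has never left the layer. Hence $\theta_t-\bar\theta\ge c$ on $\{d<\delta_t\}$. Testing with a bump function of radius $\delta_t/3$ supported in this set gives $\|\theta_t-\bar\theta\|_{H^{-1}}\ge c'\delta_t^2$.

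All moments of $N_n$ are bounded, so by the Borel--Cantelli lemma $N_n$ is almost surely eventually smaller than any positive power of $n$. By Lemma~\ref{euler}, $\int_0^t\|u\|_{C^{1,1/4}}ds\le\exp(t^{\ve/2})$ for large $t$, and the claim follows.\done

\end{document}
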